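\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Ga}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\sm}{\mathsf m}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\operatorname}

\begin{document}

\title[The bottom of the spectrum]{Infinite volume and a rank one formula for the bottom of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple real algebraic group of higher rank, $X$ its symmetric space, and $\Ga<G$ a Zariski dense discrete torsion-free subgroup of infinite covolume. We prove that there are a root $\theta$ and a number $0\le c\le (m_\theta+2m_{2\theta})/2$ such that the growth indicator of $\Ga$ is at most $\rho+c\theta$ and the bottom of the $L^2$-spectrum of $\Ga\ba X$ equals $\|\rho\|^2-c^2\|\theta\|^2$. Thus $L^2(\Ga\ba G)$ can fail to be tempered only along one root, and only by as much as a lattice does in the rank one group of that root. The resulting spectral gap is optimal for $\op{SO}(p,q)$ with $p\ge q+2$.
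\end{abstract}

\maketitle

\section{Introduction}

For a complete Riemannian manifold $\mathcal M$, put
$$\lambda_0(\mathcal M)=\inf\left\{\frac{\int\|\op{grad}f\|^2\,d\op{vol}}{\int|f|^2\,d\op{vol}}:\ 0\ne f\in C_c^\infty(\mathcal M)\right\}.$$
This is the least point of the $L^2$-spectrum of $-\Delta$, and it is also the largest eigenvalue of a positive eigenfunction \cite{Su}.

Let $G$ be a connected simple real algebraic group with symmetric space $X$, and let $\Ga<G$ be discrete and torsion-free. Fix a Cartan subspace $\fa$, identified with its dual, and a closed Weyl chamber $\fa^+$. Write $m_\alpha$ for the multiplicity of a restricted root $\alpha$ and $\rho$ for the half sum of the positive roots with multiplicity, so that $\lambda_0(X)=\|\rho\|^2$. In rank one, the work of Elstrodt, Patterson, Sullivan and Corlette (see \cite{Su}, \cite{Cor}) gives
$$\lambda_0(\Ga\ba X)=\|\rho\|^2-(\delta_\Ga-\|\rho\|)_+^2,$$
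where $\delta_\Ga$ is the critical exponent and $t_+=\max(t,0)$. In higher rank $\delta_\Ga$ is replaced by Quint's growth indicator $\psi_\Ga$ \cite{Q1}. This is the homogeneous function on $\fa^+$ whose value at a unit vector is the exponential growth rate of $\Ga$ in that direction. Wolf and Zhang \cite{WZ} showed that
\begin{equation}\label{wz}
\lambda_0(\Ga\ba X)=\|\rho\|^2-\max_{y\in\fa^+,\ \|y\|=1}\big(\psi_\Ga(y)-\rho(y)\big)_+^2 .
\end{equation}

This formula does not say which values occur. A lattice has $\psi_\Ga=2\rho$. If $G$ has higher rank and $\op{Vol}(\Ga\ba X)=\infty$, property (T) gives a gap (\cite{Leu}, \cite{Q3}). Its strongest general form is $\psi_\Ga\le2\rho-\Theta$, where $\Theta$ is the half sum of a maximal strongly orthogonal system of roots \cite{LO}. For Zariski dense $\Ga$, Edwards, Fraczyk, Lee and Oh \cite{EFLO} proved in addition that $\lambda_0(\Ga\ba X)$ is not an atom. The much stronger bound $\psi_\Ga\le\rho$ is equivalent to temperedness of $L^2(\Ga\ba G)$ \cite{LWW}. It is known under hypotheses which keep the limit cone away from walls of $\fa^+$ (\cite{KMO}, \cite{LWW}, \cite{Wo}), and it fails for some Zariski dense subgroups of infinite covolume in $\op{SO}(n,2)$ \cite{FO}.

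\medskip

Our aim is to show that Zariski density alone brings $\psi_\Ga$ down to $\rho$, up to a term of rank one. For an indivisible root $\alpha$ put $d_\alpha=m_\alpha+2m_{2\alpha}$.

\begin{thm}\label{main}
Let $G$ be a connected simple real algebraic group of rank at least two. Let $\Ga<G$ be a Zariski dense discrete torsion-free subgroup with $\op{Vol}(\Ga\ba X)=\infty$. Then there are an indivisible root $\theta\in\fa^+$ and a number $0\le c\le d_\theta/2$ such that
$$\psi_\Ga\le\rho+c\,\theta\qquad\text{and}\qquad\lambda_0(\Ga\ba X)=\|\rho\|^2-c^2\|\theta\|^2 .$$
If $c>0$, the inequality is an equality on the ray through $\theta$.
\end{thm}

The chamber $\fa^+$ contains at most two indivisible roots, so the maximum in \eqref{wz} need only be taken over at most two directions. No finite generation or regularity of $\Ga$ is assumed. Zariski density is needed: a lattice of $\op{SL}_{n-1}(\R)$, placed in $\op{SL}_n(\R)$, violates the bound for $n\ge5$.

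\begin{cor}\label{gap}
Under the same hypotheses,
$$\lambda_0(\Ga\ba X)\ \ge\ \lambda_0(X)-\tfrac14\max_\alpha d_\alpha^2\|\alpha\|^2 .$$
For $G=\op{SO}^\circ(p,q)$ with $p\ge q+2\ge4$, the right-hand side is the infimum of $\lambda_0(\Ga\ba X)$ over all such $\Ga$.
\end{cor}

For example, let $G=\op{SL}_n(\R)$ with $\|y\|^2=\op{tr}y^2$. Then $\lambda_0(X)=(n^3-n)/12$, and the bound $\psi_\Ga\le 2\rho-\Theta$ gives a gap of order $n^2$. By Corollary \ref{gap}, every Zariski dense $\Ga$ satisfies
$$\lambda_0(\Ga\ba X)\in\{0\}\cup\Big[\frac{n^3-n}{12}-\frac12,\ \frac{n^3-n}{12}\Big].$$

\begin{cor}\label{temp}
Under the same hypotheses, the real part of the joint spectrum of $\Ga\ba X$ lies in the convex hull of the Weyl orbit of $c\,\theta$. Moreover, $L^2(\Ga\ba G)$ is tempered if and only if $\psi_\Ga(\alpha)\le\rho(\alpha)$ for the one or two indivisible roots $\alpha\in\fa^+$.
\end{cor}

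The proof in \cite{EFLO} turns an atom into a finite measure on $\Ga\ba G$ invariant under $A=\exp\fa$. Fraczyk and Lee \cite{FL} exclude that measure by the high entropy method of Einsiedler and Katok \cite{EK}. We use the same method, but with no atom available we have to find the invariant measure at infinity.

We start with a random walk on $\Ga$ which has generic drift $v$ and nearly maximal entropy. We push the associated measure on $\Ga\ba G$ far in a second direction $u$, and take a limit in a compactification. The direction $u$ orders the roots, and this ordering distributes the entropy among them. The high entropy method shows that the set $\Phi_u$ of roots along which the walk is spread out is closed under addition. Since $v$ is generic, $\Phi_u$ changes in only one plane at a time as $u$ moves. Since $\Ga$ is Zariski dense, each simple root and its negative must appear in some $\Phi_u$. These two facts leave room for only one root to contribute to $\psi_\Ga-\rho$.

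\medskip

We prove that the range of $c$ is optimal only for the orthogonal groups above, and we leave the following open.

\begin{que}
What is the supremum of $c$ for $G=\op{SL}_n(\R)$? Is it $1/2$?
\end{que}

\section{Growth indicators and Schottky walks}

From now on $G$ and $\Ga$ are as in Theorem \ref{main}. Write $X=G/K$ and $o=[K]$. Let $M$ be the centralizer of $A$ in $K$, let $P=MAN$ be the minimal parabolic subgroup given by $\fa^+$, and let $\mu:G\to\fa^+$ be the Cartan projection. For $y\in\fa$ put $y^+=\mu(e^y)$, and for $b=ma\in MA$ put $\log b=\log a$. We denote the sets of roots, indivisible roots and simple roots by $\Sigma$, $\Sigma_0$ and $\Pi$. Thus
$$2\rho(y^+)=\sum_{\alpha\in\Sigma_0^+}d_\alpha|\alpha(y)|.$$

Let $\fu_\alpha$ be the root space of $-\alpha$, so that $\op{Ad}b$ multiplies lengths in $\fu_\alpha$ by $e^{-\alpha(\log b)}$. For $\alpha\in\Sigma_0$ let $U_\alpha=\exp(\fu_\alpha\oplus\fu_{2\alpha})$. In $U_\alpha$ we use the balls
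$$B_r=\{\exp(Z_1+Z_2):\ Z_i\in\fu_{i\alpha},\ \|Z_i\|\le r^i\}.$$
Put $U=\prod_{\alpha\in\Sigma_0^+}U_\alpha$ and $\check P=MAU$. By Kostant's transitivity theorem, $M^\circ$ acts irreducibly on each $\fu_\alpha$. Also $[\fu_\alpha,\fu_\beta]=\fu_{\alpha+\beta}$ whenever $\alpha,\beta,\alpha+\beta\in\Sigma$.

A \emph{root plane} is a plane spanned by two roots. A vector in the interior of $\fa^+$ is \emph{generic} if it is orthogonal to no line in which two root planes intersect. This excludes finitely many hyperplanes.

\medskip

\noindent{\bf The extremal vector.}
The function $\psi_\Ga$ is concave, upper semicontinuous and invariant under the opposition involution $\mathrm i$. It is finite exactly on the limit cone $\mathcal L$, which has non-empty interior, and it is positive on $\op{int}\mathcal L$ (\cite{Be}, \cite{Q1}). For $w\in\op{int}\mathcal L$ there is a linear form $\varphi\ge\psi_\Ga$ with $\varphi(w)=\psi_\Ga(w)$, and we call such a form \emph{tangent}. By \cite{Q2} there is then a $(\Ga,\varphi)$-conformal density. This is a $\Ga$-equivariant family $(\nu_x)_{x\in X}$ of non-zero finite measures on $G/P$ with $d\nu_x/d\nu_{x'}(\xi)=e^{-\varphi(\beta_\xi(x,x'))}$, where $\beta$ is the $\fa$-valued Busemann function. The form $\varphi\circ\mathrm i$ is tangent as well.

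If $\psi_\Ga\le\rho$, put $\eta=0$. Otherwise let $y_0$ be the point of the closed convex set $\{\psi_\Ga-\rho\ge1\}$ nearest to $0$, and put $\eta=y_0/\|y_0\|^2$ (cf.\ \cite{LWW}, \cite{Wo}). This convex set lies in $\{\eta\ge1\}$, and $\eta\ge0$ on $\fa^+$. Together with \eqref{wz} this gives
\begin{equation}\label{eta}
\psi_\Ga\le\rho+\eta,\qquad(\psi_\Ga-\rho)(\eta)=\|\eta\|^2,\qquad\lambda_0(\Ga\ba X)=\|\rho\|^2-\|\eta\|^2 .
\end{equation}
Property (T) gives $\|\eta\|<\|\rho\|$ \cite{Leu}. We have to show that $\eta=c\,\theta$, so \emph{we assume $\eta\neq0$ until Section \ref{last}}.

\medskip

\noindent{\bf Schottky walks.}
Let $D^+\subset G/P$ and $D^-\subset G/\check P$ be compact sets with non-empty interior. Assume that they are \emph{opposite}: every point of $D^+\times D^-$ has the form $(gP,g\check P)$. Let $p$ be a finitely supported probability measure on $\Ga$. Assume that for every $s\in\op{supp}p$, the element $s^{\pm1}$ is a strict contraction of $D^\pm$ into itself.

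Let $\omega=(\omega_i)_{i\in\mathbb Z}$ have law $\PP=p^{\mathbb Z}$, and let $\sigma$ be the shift. We call $(\omega_i)_{i\le0}$ the \emph{past}. Define
$$\{\xi^+(\omega)\}=\bigcap_j\omega_1\cdots\omega_jD^+,\qquad\{\xi^-(\omega)\}=\bigcap_j\omega_0^{-1}\cdots\omega_{-j}^{-1}D^- .$$
Write $\xi^-=k\check P$, where $k(\omega)\in K$ is a Borel function of the past. Then $\xi^+=kxP$ for a unique $x(\omega)\in U$, which is bounded. Put $g(\omega)=k(\omega)x(\omega)$.

We have $\omega_1k(\sigma\omega)=k(\omega)nd$, where $n(\omega)\in U$ and $d(\omega)\in MA$ depend only on the past and $\omega_1$. Hence, with $d_j(\omega)=d(\omega)\cdots d(\sigma^{j-1}\omega)$,
\begin{equation}\label{coc}
x(\omega)=n\,d\,x(\sigma\omega)\,d^{-1},\qquad\omega_1\cdots\omega_j\,g(\sigma^j\omega)=g(\omega)d_j(\omega).
\end{equation}
Since $\omega_1D^+\subset D^+$, every positive root is bounded below on $\log d$. So \eqref{coc} gives $\log d=\mu(\omega_1)+O(1)$, with a constant depending only on $D^\pm$.

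\begin{Def}
We call $p$ a \emph{Schottky walk} if, in addition, its support generates a Zariski dense subgroup and $\log d$ stays in a compact subset of $\op{int}\fa^+$. Its drift and entropies are
$$v=\EE\log d,\qquad\kappa^+=I(\omega_1;\xi^+),\qquad\kappa^-=I(\omega_0;\xi^-),$$
where $I$ denotes mutual information.
\end{Def}

\emph{Time reversal} replaces $\omega_i,P,\alpha,v,\kappa^+$ by $\omega_{1-i}^{-1},\check P,-\alpha,-v,\kappa^-$. It changes $g(\omega)$ by a bounded element of $MA$. Constructions like the following go back to \cite{Be} and \cite{Q1}; see also \cite{Sk}.

\begin{lem}\label{walk}
For every unit vector $w\in\op{int}\mathcal L$ and every $\eps>0$, there is a Schottky walk with $\big\|v/\|v\|-w\big\|<\eps$ and $\kappa^\pm\ge(\psi_\Ga(w)-\eps)\|v\|$.
\end{lem}

\begin{proof}
Given $(k_0,l_0)\in K\times K$, Zariski density provides $f\in\Ga$ with $l_0fk_0\in UP$. Then small closed balls $D^+$ and $D^-$ about $k_0P$ and $(l_0f)^{-1}\check P$ are opposite. Let $\gamma=ke^{\mu(\gamma)}l$ with $(k,l)$ near $(k_0,l_0)$ and $\mu(\gamma)$ far from the walls. Then $(\gamma f)^{\pm1}$ contracts $D^\pm$ into its interior. Finitely many such neighbourhoods cover $K\times K$.

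By the definition of $\psi_\Ga$, there are arbitrarily large $y$, with direction arbitrarily near $w$, such that at least $e^{(\psi_\Ga(w)-\eps/2)\|y\|}$ elements $\gamma\in\Ga$ satisfy $\|\mu(\gamma)-y\|\le1$. A fixed proportion of them belong to the same $f,D^\pm$. Let $S$ be the set of the corresponding elements $\gamma f$.

Suppose that $s,s'\in S$ and that $sD^+$ meets $s'D^+$. Choose a bounded $g$ with $gP\in sD^+\cap s'D^+$ and $g\check P\in D^-$. As in \eqref{coc}, $s=gdg_1^{-1}$ and $s'=gd'g_2^{-1}$, with $g_1,g_2$ bounded and $\log d,\log d'=y+O(1)$. So $s^{-1}s'$ is bounded. The same argument applies to inverses. Since $\Ga$ is discrete, we may keep a fixed proportion of $S$ so that the sets $sD^+$ are pairwise disjoint, and so are the sets $s^{-1}D^-$.

Fix $s_0\in S$, with fixed points $\xi_0^\pm\in D^\pm$. Choose finitely many $\gamma\in\Ga$ which generate a Zariski dense subgroup and have $\gamma\xi_0^+$ opposite to $\xi_0^-$. For large $j$, the elements $s_0^j\gamma s_0^j$ have the required contraction properties and their Cartan projections are far from the walls. Let $p$ give them a very small positive mass, and spread the remaining mass uniformly over $S$. Then $p$ is a Schottky walk with $v=y+O(1)$. By disjointness and Fano's inequality, $\kappa^\pm\ge\log|S|-1$. It remains to take $y$ large.
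\end{proof}

\section{Dimensions along root groups}

Fix a Schottky walk with generic drift $v$. For $u\in\fa$ and $\alpha\in\Sigma_0^+$ put $t_\alpha=\alpha(u)/\alpha(v)$. If these numbers are distinct, we list $\Sigma_0^+$ by decreasing $t_\alpha$ and call the result the \emph{ordering} $u$. Every simple root is first in some ordering and last in another: take $u$ near plus or minus the corresponding fundamental coweight.

The hyperplane $\{t_\alpha=t_\beta\}$ is orthogonal to the line $L\cap v^\perp$, where $L$ is the span of $\alpha$ and $\beta$. Since $v$ is generic, distinct root planes give distinct hyperplanes. Therefore, when $u$ crosses one of these hyperplanes at a general point, the roots of $\Sigma_0^+\cap L$ are consecutive, their order is reversed, and nothing else changes. We say that the two orderings are \emph{adjacent across $L$}. This makes the set of orderings a finite connected graph.

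Fix $u$ and $\alpha\in\Sigma_0^+$. The root groups after $\alpha$ form a group $U_{>}$, which is normalized by $U_\alpha$. Write
$$x=x_<\,x_\alpha\,x_>,$$
where $x_<$ is in the ordered product of the earlier root groups, $x_\alpha\in U_\alpha$ and $x_>\in U_>$. Let $\tau_\omega$ be the conditional law of $x_\alpha$ given the past and $x_<$. Define $h_u(\alpha)\ge0$ by
$$h_u(\alpha)\,\alpha(v)=I(\omega_1;x_\alpha\mid\text{past},x_<).$$
The coordinate $x_<$ parametrizes the coset $xU_\alpha U_>$, and the map $x'\mapsto ndx'd^{-1}$ in \eqref{coc} permutes these cosets. Hence
\begin{equation}\label{self}
\tau_\omega\text{, conditioned on }\omega_1\text{, is a left translate of }d\,\tau_{\sigma\omega}\,d^{-1}.
\end{equation}

The first part of the next lemma is a Ledrappier--Young formula \cite{LY}. For random walks on $\op{SL}_n(\R)$, see \cite{LL}.

\begin{lem}\label{dim}
\begin{enumerate}
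\item As $r\to0$, $\log\tau_\omega(x_\alpha B_r)/\log r\to h_u(\alpha)$ in probability.
\item Let $V(\omega)$ be the smallest connected subgroup of $U_\alpha$ which is normalized by $A$ and has a left coset carrying $\tau_\omega$. Then $V(\omega)$ is almost surely constant, equal to $\{e\}$, $\exp\fu_{2\alpha}$ or $U_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $0\le r\le\infty$, let $q(\omega,r)$ be the conditional probability of the letter $\omega_1$, given the past, $x_<$, and the event that the $U_\alpha$-coordinate lies in $x_\alpha B_r$. By \eqref{self},
\begin{equation}\label{rec}
\tau_\omega(x_\alpha B_r)=\frac{q(\omega,\infty)}{q(\omega,r)}\ \tau_{\sigma\omega}\big(x_\alpha(\sigma\omega)B_{r'}\big),\qquad r'=re^{\alpha(\log d)} .
\end{equation}

Covering a ball by smaller balls shows that $\int_{zB_r}\tau(z'B_r)^{-1}d\tau(z')\le C$ for every finite measure $\tau$ on $U_\alpha$ and all $z,r$. This has two consequences. First, the conditional expectation of $1/q(\omega,r)$ given the past is bounded, so $\log q$ is uniformly integrable. Second, averaging over the balls $zB_r$ is uniformly bounded on $L^1(\tau)$, and so converges strongly to the identity as $r\to0$. It follows that $\log q(\omega,r)\to\log q(\omega,0)$ in $L^1(\PP)$ as $r\to0$, even when $r$ is allowed to depend on the past.

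Iterate \eqref{rec} until the ball contains the whole support. This takes $(1+o(1))|\log r|/\alpha(v)$ steps, and the radius at $\sigma^j\omega$ depends only on the past of $\sigma^j\omega$. Since $\EE\log\big(q(\omega,0)/q(\omega,\infty)\big)=h_u(\alpha)\alpha(v)$, the ergodic theorem gives (1).

(2) By \eqref{self}, $dV(\sigma\omega)d^{-1}\subset V(\omega)$. Equality holds because the two dimensions have the same law. Let $m(\omega)$ be the $M$-part of $d(\omega)$. Then $m^{-1}V(\omega)m$ is invariant under the skew product $(\omega,m)\mapsto(\sigma\omega,m(\omega)^{-1}m)$, where $M$ carries its Haar measure. Through the map $(\omega,m)\mapsto k(\omega)mAU$, this skew product is the natural extension of a stationary random walk on $G/AU$ with steps $\omega_i^{-1}$.

By Guivarc'h and Raugi \cite{GR}, a Zariski dense walk has only finitely many ergodic stationary measures on $G/AU$. The right action of $M$ permutes them, so $M^\circ$ preserves each one. Hence $M^\circ$ normalizes $V(\omega)$. Irreducibility leaves the three stated possibilities, and ergodicity of $\sigma$ makes $V$ constant.
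\end{proof}

Define $h_u(-\alpha)$ and the subgroup $V<U_{-\alpha}$ by time reversal, with the same vector $u$. The negative roots are then listed in the opposite order. Let $\Phi_u$ be the set of $\beta\in\Sigma$ such that $\exp\fu_\beta$ lies in one of the groups $V$. For $\alpha\in\Sigma_0$ put
$$n_u(\alpha)=m_\alpha1_{\Phi_u}(\alpha)+2m_{2\alpha}1_{\Phi_u}(2\alpha).$$
This is the dimension of $V$ with respect to the balls $B_r$, so $h_u\le n_u$ by Lemma \ref{dim}.

\begin{lem}\label{loc}
\begin{enumerate}
\item $\sum_{\alpha\in\Sigma_0^+}h_u(\pm\alpha)\alpha(v)=\kappa^\pm$.
\item If $\alpha$ is first in $u$, then $\alpha\in\Phi_u$. If $\alpha$ is last, then $-\alpha\in\Phi_u$.
\item If $u,u'$ are adjacent across $L$, then $h_u=h_{u'}$ and $\Phi_u=\Phi_{u'}$ outside $L$.
\item If moreover $\alpha$ is a simple root of $\Sigma^+\cap L$ and $\pm\alpha\in\Phi_u$, then $\alpha$ or $-\alpha$ lies in $\Phi_{u'}$.
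\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the chain rule for information. For (2), the law of $\xi^+$ is independent of the past. Its support is invariant under a Zariski dense semigroup, so it is Zariski dense. Hence the first coordinate of $x$ does not lie in a proper coset. The claim about the last root follows by time reversal. Part (3) holds because a root outside $L$ has the same earlier and later roots in $u$ and in $u'$.

In (4), $\alpha$ is first or last among the roots of $L$. By time reversal we may assume that it is last in $u$, hence first in $u'$. Up to translation, the measure $\tau_\omega$ for $u$ is then obtained from the one for $u'$ by further conditioning. So the group $V$ for $u$ is contained in the one for $u'$.
\end{proof}

\section{High entropy at infinity}

We keep the walk and the vector $u$. This section proves the following.

\begin{prop}\label{key}
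\begin{enumerate}
\item For all $y\in\fa$,
$$\sum_{\alpha\in\Sigma_0^+}\big(h_u(\alpha)+h_u(-\alpha)\big)|\alpha(y)|\le2\rho(y^+)+2\|\eta\|\|y\| .$$
\item Let $\beta_1,\beta_2\in\Phi_u$ be linearly independent, with $\beta_i/2\notin\Phi_u$. Suppose that $\beta_1+\beta_2$ equals $\alpha$ or $2\alpha$, where $\alpha\in\Sigma_0$, and put $d'=d_\alpha$ or $d'=2m_{2\alpha}$ respectively. Then for every tangent form $\varphi$,
$$h_u(\alpha)\ge d'-\frac{\varphi(v)-\min\kappa^\pm}{|\alpha(v)|}.$$
\end{enumerate}
\end{prop}

We first recall the high entropy method. Let $G$ act continuously and locally freely on the right of a compact metric space $Z$, with unipotent subgroups acting freely. Let $\sm$ be an $A$-invariant probability measure on $Z$. Denote its leafwise measures on $U_\alpha$ by $\sm_z^\alpha$, and put $\sm_z^{2\alpha}=\sm_z^\alpha$. For $z$ and $zn$ in a suitable conull set, with $n\in U_\alpha$, we have $e\in\op{supp}\sm^\alpha_z$ and $\sm^\alpha_{zn}\propto n^{-1}\sm^\alpha_z$. By the ergodic theorem, for almost every $z$ the ratio $\log\sm_z^\alpha(B_r)/\log r$ has the same limit $\delta_\alpha(z)$ as $r\to0$ and as $r\to\infty$.

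\begin{thm}[Einsiedler--Katok, {\cite[Theorem 8.4, Proposition 8.8]{EK}}]\label{ek}
The following hold for almost every $z$.
\begin{enumerate}
\item For regular $y\in\fa$, the leafwise measure on $U_y=\prod_{\alpha(y)>0}U_\alpha$ is proportional to the image of $\bigotimes_{\alpha(y)>0}\sm_z^\alpha$ under multiplication.
\item Let $\beta_1,\beta_2$ be linearly independent roots whose sum is a root. Let $Y_i$ be the $\fu_{\beta_i}$-component of the logarithm of a point of $\op{supp}\sm_z^{\beta_i}$. Then $\sm_z^{\beta_1+\beta_2}$ is invariant under translation by $\exp[Y_1,Y_2]$.
\end{enumerate}
\end{thm}

The space $Z$ need not be homogeneous; see also \cite[Section 2.3]{ABZ} for this form of (2).

\medskip

\noindent{\bf A compactification.}
We need a space $Z$ which remembers the growth of $\Ga$. Fix a small open neighbourhood $\mathcal O$ of $e$ in $G$. Call a set $F\subset G$ \emph{$(y,s)$-thin} if, for every $g\in G$, the set $(F\cap g\mathcal O)e^yo$ contains at most $e^s$ points at mutual distances greater than $1$. Thinness passes to closures and to Chabauty limits of closed sets.

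Call a left $\Ga$-invariant Borel function $f$ on $G$ \emph{$y$-admissible} if $\{f\le s\}$ is $(y,s)$-thin for every $s$. By volume growth in $X$, an admissible function stays admissible when truncated at $C(1+\|y\|)$, for a suitable constant $C$. We always truncate in this way.

Let $E$ be a positive eigenfunction on $\Ga\ba X$ with eigenvalue $\lambda_0=\lambda_0(\Ga\ba X)$. By the Harnack inequality, $\log E$ is Lipschitz. Let $(\nu_x)$ be a $(\Ga,\varphi)$-conformal density, and let $R\subset U$ be the exponential of the open unit ball.

\begin{lem}\label{adm}
For a suitable term $o(\|y\|)$, the function
$$f_y(g)=\rho(y^+)+\|\eta\|\|y\|+o(\|y\|)+\log E(go)-\log E(ge^yo)$$
is $y$-admissible. For a suitable $C$ and all large $t$, the function
$$f_t^+(g)=C+\log\frac{\nu_{go}(gRP)}{\nu_{go}(ge^{tv}RP)}$$
is $tv$-admissible. Here the ratio is $\infty$ if its denominator vanishes.
\end{lem}

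\begin{proof}
Let $g_1,\dots,g_l\in g\mathcal O$ be such that the points $g_ie^yo$ are $1$-separated. At time $t=\|y\|/(2\|\eta\|)$, the heat kernel of $X$ between $go$ and any point near $g_ie^yo$ is at least
$$\exp\big(-\|\rho\|^2t-\rho(y^+)-\|y\|^2/(4t)-o(\|y\|)\big)$$
by \cite{AJ}. Since $e^{t\Delta}E\le e^{-\lambda_0t}E$, the last formula in \eqref{eta} gives
$$\sum_iE(g_ie^yo)\le e^{\rho(y^+)+\|\eta\|\|y\|+o(\|y\|)}E(go).$$
As $E(g_io)\asymp E(go)$, the first claim follows.

Now let $y=tv$. For $\mathcal O$ small and $t$ large, $g_ie^yRP\subset g_jRP$ for all $i,j$. The sets $g_ie^yRP$ have bounded overlap. Indeed, if $g_inP=g_jn'P$ with $n,n'\in e^yRe^{-y}$, then $(g_jn')^{-1}g_in$ is a bounded element of $P$, and so $e^{-y}g_j^{-1}g_ie^y$ is bounded. Hence
$$\sum_i\nu_{go}(g_ie^yRP)\ll\min_j\nu_{go}(g_jRP).$$
As $\nu_{g_io}\asymp\nu_{go}$, the second claim follows.
\end{proof}

Time reversal, with the form $\varphi\circ\mathrm i$, gives $(-tv)$-admissible functions $f_t^-$. Fix a countable dense symmetric set $\mathcal Y$ of regular vectors. Let $(F_j)$ list the closures of the sets $\{f_{ty}\le s\}$ and $\{f_t^\pm\le s\}$, for $y\in\mathcal Y$ and $s,t\in\mathbb N$.

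Let $\mathcal C$ be the compact space of closed subsets of $G$, with the action $F\cdot g=g^{-1}F$. Let $Z_0\subset\mathcal C^{\mathbb N}$ be the closure of the image of the equivariant map
$$\Ga\ba G\to\mathcal C^{\mathbb N},\qquad\Ga g\mapsto(g^{-1}F_j)_j .$$
Put $Z=Z_0\times\Lambda\ba G$, where $\Lambda$ is a cocompact lattice. The second factor only supplies the freeness assumptions.

Fix $C_0>\max|t_\alpha|$. Choose $r_T\to\infty$ with $r_T=o(T)$, such that $\log d_j-jv=o(r_T)$ in probability for $j=\lfloor C_0T\rfloor$. Let $\sm_T$ be the law of
\begin{equation}\label{mT}
\Ga\,g(\omega)\,e^{Tu+\zeta}\,m .
\end{equation}
Here $\zeta$ is uniform in the ball of radius $r_T$ in $\fa$, $m$ is uniform in $M$, and $\omega,\zeta,m$ are independent. The measures $\sm_T$ are asymptotically $A$-invariant in total variation. Pass to a sequence $T\to\infty$ along which their images in $Z_0$ converge. Let $\sm$ be the product of the limit with the Haar probability measure of $\Lambda\ba G$. It is an $A$-invariant probability measure on $Z$.

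\medskip

\noindent{\bf Upper bounds.}
For regular $y$ put $D_z(y)=\sum_{\alpha\in\Sigma_0,\ \alpha(y)>0}\delta_\alpha(z)\alpha(y)$.

\begin{lem}\label{up}
We have $\int D_z(\pm v)\,d\sm\le\varphi(v)$, and for $y\in\mathcal Y$,
$$\int\big(D_z(y)+D_z(-y)\big)\,d\sm\le2\rho(y^+)+2\|\eta\|\|y\| .$$
\end{lem}

\begin{proof}
Let $(f_t)$ be one of our families of $ty$-admissible functions, where $y\in\mathcal Y\cup\{\pm v\}$. We first claim that
\begin{equation}\label{thin}
\int D_z(y)\,d\sm\le\liminf_{t\to\infty}\liminf_{T\to\infty}\frac1t\int f_t\,d\sm_T .
\end{equation}
Let $z_{t,s}\in\mathcal C$ be the coordinate of $z$ which corresponds to $\{f_t\le s\}$. It is $(ty,s)$-thin. The function $s_t(z)=\min\{s:e\in z_{t,s}\}$ is lower semicontinuous and $O(t)$, and it is at most $f_t+1$ on the image of $\Ga\ba G$. So it suffices to show that $\sm\{s_t<t(D_z(y)-2\eps)\}\to0$ for every $\eps>0$.

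Outside a set of arbitrarily small measure, we can partition $Z$ measurably into bounded pieces of $U_y$-orbits, on which the conditional measures are the normalized leafwise measures. Let $R'$ be the set of $n\in U_y$ which move $o$ by at most $1$. By Theorem \ref{ek}(1), after discarding a further small set, each remaining point $z$ has the following property for all large $t$: the set $ze^{ty}R'e^{-ty}$ has conditional measure at most $e^{-t(D_z(y)-\eps)}$.

Fix a piece and an integer $s$, and consider the remaining points of the piece with $s_t(z)=s<t(D_z(y)-2\eps)$. Since $s_t(zn)\le s$ implies $n\in z_{t,s}$, thinness shows that these points are covered by $O(e^s)$ sets of the above form, centred at such points. Their conditional measure is therefore $O(e^{-\eps t})$. Summing over the $O(t)$ values of $s$ proves \eqref{thin}.

For $y\in\mathcal Y$, the non-constant part of $f_{ty}+f_{-ty}$ is $\chi(g)-\chi(ge^{-ty})$, where $\chi(g)=\log E(go)-\log E(ge^{ty}o)$ is bounded. Its $\sm_T$-integral tends to $0$. This gives the second assertion.

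For the first, put $\ell(g)=\log\nu_{go}(gRP)$. This function is left $\Ga$-invariant and right $M$-invariant. It is bounded on the support of $\sm_T$, because $\xi^+(\omega)$ lies in the limit set and $\op{supp}\nu_o$ contains the limit set \cite{Be}. Let $g=g(\omega)e^{Tu+\zeta}m$ and $j=\lceil(1+\eps)t\rceil$. Conformality gives
$$0\le\log\frac{\nu_{go}(gRP)}{\nu_{go}(gd_jRP)}=\varphi(\log d_j)+\ell(g)-\ell(gd_j)+O(1).$$
By \eqref{coc}, $\ell(g)$ and $\ell(gd_j)$ have the same law. So this quantity has mean $j\varphi(v)+O(1)$, uniformly in $T$. When $\log d_j-tv\in\fa^+$, it is at least $f_t^+(g)-C$. The probability of that event does not depend on $T$ and tends to $1$ with $t$. On its complement we use $f_t^+=O(t)$. Thus \eqref{thin} gives $\int D_z(v)\,d\sm\le(1+\eps)\varphi(v)$. Time reversal handles $-v$.
\end{proof}

\noindent{\bf Lower bounds.}

\begin{lem}\label{low}
For almost every $z$ we have $\delta_\alpha(z)\ge h_u(\alpha)$ for all $\alpha\in\Sigma_0$. Moreover, if $\beta\in\Phi_u$ and $\beta/2\notin\Phi_u$, then the $\fu_\beta$-components of $\log\op{supp}\sm_z^\beta$ span $\fu_\beta$.
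\end{lem}

\begin{proof}
Changing $g(\omega)$ by a bounded element of $MA$ changes $\sm_T$ by $o(1)$ in total variation. So by time reversal we may assume that $\alpha>0$ and $\beta\in\{\alpha,2\alpha\}$. We will write $\sm$ as an average of copies of the measures $\tau_\omega$.

Let $j_0=\lfloor C_0T\rfloor$ and $y_T=Tu+j_0v+\zeta$. By \eqref{coc}, stationarity and the choice of $r_T$, replacing $Tu+\zeta$ by $y_T$ in \eqref{mT} changes $\sm_T$ by $o(1)$ in total variation. Let $j$ be the first time at which $\alpha(\log d_j)\ge\alpha(y_T)$. Put $\omega'=\sigma^j\omega$ and $b=d_j^{-1}e^{y_T}m$. Then $\alpha(\log b)=O(1)$, and in probability
$$\log b=T(u-t_\alpha v)+o(T).$$
Every root after $\alpha$ is negative on $u-t_\alpha v$. Hence $b^{-1}x_>(\omega')b\to e$ in probability. With all coordinates evaluated at $\omega'$, our random point is
$$\Ga g(\omega')b=(\Ga kx_<b)\,(b^{-1}x_\alpha b)\,(b^{-1}x_>b).$$

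Since $j$ is a stopping time, the conditional law of $x_\alpha$ given $b$, $x_<$ and the past of $\omega'$ is $\tau_{\omega'}$. The law of $\omega'$ is at most $C\,\PP$, with $C$ independent of $T$. Indeed, the increments $\alpha(\log d)$ are bounded above and away from $0$, so only boundedly many values of $j$ are compatible with a given $\omega'$ and $\zeta$.

The point $\Ga kx_<b\in Z_0$, the action of $b$ on $U_\alpha$, and the measure $\tau_{\omega'}$ all range over compact spaces. Passing to a limit of their joint laws, we obtain
\begin{equation}\label{mix}
\sm=\int z\cdot(b^{-1}\tau b)\ dQ(z,b,\tau),
\end{equation}
where the $Q$-law of $\tau$ is absolutely continuous with respect to the $\PP$-law of $\tau_\omega$.

By Lemma \ref{dim}(1), almost every $\tau$ vanishes on all bounded sets whose upper box dimension, for the balls $B_r$, is less than $h_u(\alpha)$. Let $h'<h_u(\alpha)$ and $r_0>0$. Consider the points $z$ of our conull set with $\sm_z^\alpha(B_r)\ge r^{h'}\sm_z^\alpha(B_1)$ for all $r<r_0$. They meet each bounded part of a $U_\alpha$-orbit in a set of upper box dimension at most $h'$. By \eqref{mix} they form a null set, which proves $\delta_\alpha\ge h_u(\alpha)$.

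Finally, for $Q$-almost every $(z,b,\tau)$ and $(b^{-1}\tau b)$-almost every $n,n'$, both $zn$ and $zn'$ lie in the conull set. Hence $n^{-1}n'\in\op{supp}\sm^\alpha_{zn}$. The second assertion now follows from the definition of $V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Part (1) follows from Lemmas \ref{up} and \ref{low}, since $\mathcal Y$ is dense.

For (2), put $\beta=\beta_1+\beta_2$. By Lemma \ref{low} and Theorem \ref{ek}(2), $\sm_z^\alpha$ is invariant under the exponentials of a spanning subset of $\fu_\beta$. These generate a cocompact subgroup of $\exp(\fu_\beta\oplus\fu_{2\beta})$. So $\sm_z^\alpha(B_r)\gg r^{d'}$ as $r\to\infty$, that is, $\delta_\alpha\ge d'$ almost everywhere. Suppose $\alpha>0$. By Lemmas \ref{loc}(1), \ref{low} and \ref{up},
$$\kappa^++(d'-h_u(\alpha))\alpha(v)\le\int D_z(v)\,d\sm\le\varphi(v).$$
For $\alpha<0$ use $-v$ and $\kappa^-$.
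\end{proof}

\section{Wall crossing}

We now let the walk become extremal. Call $\theta\in\Sigma$ a \emph{double} at $u$ if $\pm\theta\in\Phi_u$.

\begin{prop}\label{data}
There is a finite connected graph, with edges labelled by root planes, and for each vertex $u$ there are a set $\Phi_u\subset\Sigma$ and an even function $c_u$ on $\Sigma_0$, such that the following hold.
\begin{enumerate}
\item[(P1)] If $\alpha,\beta\in\Phi_u$ are not negatively proportional and $\alpha+\beta\in\Sigma$, then $\alpha+\beta\in\Phi_u$.
\item[(P2)] Each element of $\pm\Pi$ lies in some $\Phi_u$. In rank two, each $\Phi_u$ contains one simple root and the negative of the other.
\item[(P3)] Let $u,u'$ be adjacent across $L$. Then $\Phi_u\setminus L=\Phi_{u'}\setminus L$. If $\Sigma\cap L$ is irreducible and lies in $\Phi_u$, then it lies in $\Phi_{u'}$. If a simple root $\alpha$ of $\Sigma^+\cap L$ is a double at $u$, then $\alpha$ or $-\alpha$ lies in $\Phi_{u'}$.
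\item[(P4)] $2c_u(\alpha)\le n_u(\alpha)+n_u(-\alpha)-d_\alpha$. Equality holds if some double is neither orthogonal nor proportional to $\alpha$.
\item[(P5)] The function $F_u(y)=\sum_{\alpha\in\Sigma_0^+}c_u(\alpha)|\alpha(y)|$ satisfies $F_u(y)\le\|\eta\|\|y\|$, with equality at $y=\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Move along a segment from a generic point of $\op{int}\mathcal L$ to $\eta$. By concavity and semicontinuity, this gives generic unit vectors $w_j\in\op{int}\mathcal L$ with $w_j\to\eta/\|\eta\|$ and $(\psi_\Ga-\rho)(w_j)\to\|\eta\|$. Take $\varphi$ tangent at $w_j$, and apply Lemma \ref{walk} with $\eps_j\to0$. If $\eps_j$ is small enough in terms of $w_j$, then $v$ is generic, and the error term in Proposition \ref{key}(2) is as small as we wish.

Since $h_u\le n_u$, that proposition then shows that $\beta_1+\beta_2\in\Phi_u$. The restriction $\beta_i/2\notin\Phi_u$ is removed by adding $\beta_i/2$ twice. Also $\alpha\in\Phi_u$ and $2\alpha\in\Sigma$ imply $2\alpha\in\Phi_u$, by Lemma \ref{dim}(2). This proves (P1).

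Suppose that a double $\theta$ is neither orthogonal nor proportional to $\alpha$. By (P1), every multiple $\beta$ of $\alpha$ in $\Phi_u$ is a sum $(\beta\mp\theta)\pm\theta$ of elements of $\Phi_u$. So $h_u(\pm\alpha)$ is as close as we wish to $n_u(\pm\alpha)$. In particular, if $\Sigma\cap L\subset\Phi_u$ is irreducible, then $h_u(\alpha)$ is close to $d_\alpha$ on $\Sigma_0\cap L$. By Lemma \ref{loc}(1) and (3) the same holds for $h_{u'}$, and hence $\Sigma\cap L\subset\Phi_{u'}$. The rest of (P2) and (P3) is Lemma \ref{loc}.

Pass to a subsequence on which the labelled graph of orderings and the sets $\Phi_u$ are constant and the functions $h_u$ converge. Let $c_u(\alpha)$ be the limit of $(h_u(\alpha)+h_u(-\alpha)-d_\alpha)/2$. Then (P4) holds, and the inequality in (P5) is Proposition \ref{key}(1). By Lemma \ref{loc}(1),
$$F_u(\eta/\|\eta\|)=\lim\frac{(\kappa^++\kappa^-)/2-\rho(v)}{\|v\|}\ge\|\eta\| .\qedhere$$
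\end{proof}

The functions $F_u$ are analogous to those in the temperedness criterion of Benoist and Kobayashi \cite{BK}. The rest of the argument concerns only root systems.

By (P1), the doubles at $u$ form a root system. We call its irreducible components the \emph{blocks} at $u$. A block is \emph{essential} if it is not orthogonal to $\eta$.

\begin{prop}\label{one}
At some vertex there is exactly one essential block, and it has rank one.
\end{prop}

We begin with three remarks.
\begin{enumerate}
\item[(a)] We have $\Phi_u\ne\Sigma$. Otherwise $F_u(y)=\rho(y^+)$, which contradicts (P5) because $\|\eta\|<\|\rho\|$.
\item[(b)] Let $\theta$ be a double. On the roots not proportional to $\theta$, the reflection $s_\theta$ preserves $\Phi_u$ and $c_u$. This follows from (P1), applied along $\theta$-strings, and from (P4).
\item[(c)] Suppose that $\alpha$ lies in the span of two blocks whose Weyl groups contain $-1$, and is orthogonal to neither. Then $\pm\alpha\notin\Phi_u$. Otherwise (b) would make $\alpha$ a double joining the two blocks.
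\end{enumerate}

\begin{lem}\label{persist}
Let $u,u'$ be adjacent across $L$, and let $B\not\subset L$ be a block at $u$. Then $B$ is a block at $u'$, and $\Phi_u,\Phi_{u'}$ agree on the roots not orthogonal to $B$.
\end{lem}

\begin{proof}
Since $B$ is irreducible, $B\setminus L$ has the same span as $B$. So a root $\alpha\in L$ which is not orthogonal to $B$ is not orthogonal to some $\theta\in B\setminus L$. This $\theta$ is a double at both vertices, and $s_\theta\alpha\notin L$. The second claim follows from (b) and (P3). It shows that $B$ lies in a block $B'$ at $u'$, and by symmetry $B'=B$.
\end{proof}

\begin{lem}\label{small}
No block of rank at least two is a block at every vertex. Moreover, every block has rank one, with one possible exception: if $\Sigma=BC_r$ with $r\ge3$, a block may be
$$C_{ij}=\{\pm2e_i,\ \pm2e_j,\ \pm e_i\pm e_j\}.$$
\end{lem}

\begin{proof}
First let $G$ have rank two. A block of rank two is $\Sigma$, or $C_{12}\subset BC_2$, or the set of long roots of $G_2$. By (P2), $\Phi_u$ contains a shortest root. In each case (P1) then gives $\Phi_u=\Sigma$, contradicting (a).

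Now let $G$ have rank at least three, and suppose that $B$ is a block of rank at least two at every vertex. Let $\alpha\in\Pi$ be not orthogonal to $B$, and suppose that $B\cup\{\alpha\}$ lies in no plane. By (P3) and Lemma \ref{persist}, the set $\Phi_u\cap\{\pm\alpha\}$ does not depend on $u$. By (P2), $\alpha$ is then a double, so $\alpha\in B$. If $B$ has rank at least three, connectedness of the Dynkin diagram gives $\Pi\subset B$, contradicting (a). If $B$ has rank two, irreducibility of $\Sigma$ provides such an $\alpha$ outside the span of $B$, which is again a contradiction. This proves the first claim.

By Lemma \ref{persist} and (P3), a block of rank at least three, or a block equal to $\Sigma\cap L$ for a root plane $L$, would be a block at every vertex. The only other irreducible systems of rank two allowed by (P1) are the $C_{ij}$.
\end{proof}

In particular, the Weyl group of every block contains $-1$.

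\begin{lem}\label{ext}
At every vertex, $\eta$ lies in the span of the blocks. If $\fe$ is the span of a non-empty family of essential blocks, then
$$F_\fe(\eta):=\sum_{\alpha\in\Sigma_0^+\cap\fe}c_u(\alpha)|\alpha(\eta)|>0 .$$
\end{lem}

\begin{proof}
Let $\fe$ be the span of any family of blocks, and write $y=y'+y''\in\fe\oplus\fe^\perp$. Decompose $F_u=F_\fe+F_{\fe^\perp}+F'$, where $F'$ is the sum over the remaining roots. By (P4), $c_u(\alpha)\le0$ unless $\alpha$ is proportional to a double. So $F'$ is concave. By (b), it is even in $y'$ and in $y''$ separately. Hence $F'(y)\le F'(y')$ and $F'(y)\le F'(y'')$.

If the family consists of all blocks, then $F_{\fe^\perp}\le0$. So $\|\eta\|^2=F_u(\eta)\le F_u(\eta')\le\|\eta\|\|\eta'\|$, and $\eta=\eta'$. For a general family,
$$\|\eta\|^2\le F_\fe(\eta)+F_u(\eta'')\le F_\fe(\eta)+\|\eta\|\|\eta''\|,$$
which gives the second claim.
\end{proof}

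\begin{lem}\label{split}
There is no decomposition $\eta=\eta'+\eta''$ into non-zero vectors which, at every vertex, lie in the spans of disjoint families of blocks.
\end{lem}

\begin{proof}
Such vectors are orthogonal. As $\Sigma$ is irreducible, they are not both in $\fa^+$. Since their sum is in $\fa^+$, some $\alpha\in\Pi$ is orthogonal to neither. So at every vertex at least two blocks are not orthogonal to $\alpha$.

Let $u,u'$ be adjacent across $L$. We claim that $\Phi_u\cap\{\pm\alpha\}=\Phi_{u'}\cap\{\pm\alpha\}$. This is clear if $\alpha\notin L$. It follows from Lemma \ref{persist} if one of those blocks, at $u$ or at $u'$, is not contained in $L$. In the remaining case two of them span $L$ at each of $u$ and $u'$, and both sets are empty by (c). By (P2), $\alpha$ is therefore a double at every vertex. It joins two blocks, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
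There is an essential block at every vertex, by Lemma \ref{ext}. Suppose that $G$ has rank two and that there are two blocks at $u$. One of the simple roots is orthogonal to neither, so (c) contradicts (P2). We may thus assume that the rank is at least three.

Let $u,u'$ be adjacent across $L$. By Lemma \ref{persist}, they have the same blocks not contained in $L$. By Lemma \ref{ext}, the sum $\eta_L$ of the components of $\eta$ along the blocks contained in $L$ is the same at $u$ and $u'$. If $\Sigma\cap L$ is reducible or of type $A_2$, then $\eta_L$ determines the essential blocks in $L$. So the essential blocks can change only across planes of type $B_2$ or $BC_2$.

\medskip

\noindent\emph{Case 1: $\Sigma$ is reduced.}
All blocks have rank one. Call two essential blocks \emph{linked} if they span a plane of type $B_2$. Their roots are then long, since the sum of two orthogonal short roots of $B_2$ is a root.

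No block is linked to two others. Otherwise the three blocks are $\pm2e_1,\pm2e_2,\pm2e_3$ in a subsystem of type $C_3$. Let $\fe$ be their span, and let $y_1\ge y_2\ge y_3$ be the numbers $|e_i(\eta)|$. The long and short multiplicities satisfy $m_l\le m_s$. By (c) and (P4),
$$F_\fe(\eta)\le m_l(y_1+y_2+y_3)-m_s(2y_1+y_2)\le0,$$
which contradicts Lemma \ref{ext}.

So the essential blocks fall into \emph{clusters}, each a linked pair or an unlinked block. Suppose that the essential blocks change across $L$. Since $\eta_L$ does not change, those in $L$ are the long pair on one side and one short block on the other. Each of these is a whole cluster. Hence the set of components of $\eta$ along the clusters does not depend on the vertex. By Lemma \ref{split} there is only one cluster. If it were a pair at every vertex, it would be the same pair throughout, again contradicting Lemma \ref{split}. So at some vertex it is a single block.

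\medskip

\noindent\emph{Case 2: $\Sigma=BC_r$.}
Let $m_1,m_2,m$ be the multiplicities of $e_i$, $2e_i$ and $e_i\pm e_j$; then $m_2\le m$. Put $\eta_i=e_i(\eta)\ge0$ and $\mathcal I=\{i:\eta_i>0\}$. By (P1), distinct blocks involve disjoint sets of coordinates. By Lemma \ref{ext}, each $i\in\mathcal I$ is of one of two kinds at $u$:
\begin{itemize}
\item $i$ is \emph{matched} with some $j\in\mathcal I$, and its block is $\{\pm(e_i+e_j)\}$ or $C_{ij}$;
\item $i$ is \emph{single}, and its block spans $\R e_i$ or equals $C_{il}$ with $l\notin\mathcal I$. We put $a_i=0$ or $a_i=1$ respectively.
\end{itemize}

We claim that there are at most two singles. Write $c_i=c_u(e_i)$. By (P4), $c_i\le m_2+m_1/2$, and $c_i\le m_2-m_1/2$ if $\pm e_i\notin\Phi_u$. For singles $i\ne j$, the roots $\pm e_i\pm e_j$ are not in $\Phi_u$, by (c). So $\Phi_u$ does not meet both $\{\pm e_i\}$ and $\{\pm e_j\}$, and
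\begin{equation}\label{cc}
c_i+c_j\le2m_2\le2m .
\end{equation}
Suppose that $1,2,3$ are singles, labelled so that $\eta_1\ge\eta_2\ge\eta_3$. Let $\fe$ be the span of their blocks, and put $a=a_1+a_2+a_3$. By (c) and (P4),
$$F_\fe(\eta)=\sum_{i=1}^3b_i\eta_i,\qquad b_i=c_i+m(2a_i-a)-m(3-i).$$
By \eqref{cc}, $b_1+b_2\le0$ and $b_1+b_2+b_3\le0$. We also have $b_1\le0$. Indeed, if $a_1=1$, then $\pm e_1\notin\Phi_u$ and so $c_1\le m\le ma$. If $a_1=0$, then Lemma \ref{ext} for the block of $2$ gives $c_2+ma_2>0$, and so $c_1\le m(2+a)$ by \eqref{cc}. Summation by parts now gives $F_\fe(\eta)\le0$, contradicting Lemma \ref{ext}. This proves the claim.

Along an edge, the matching can change only by turning a matched pair into two singles, or conversely. Partition $\mathcal I$ into the matched pairs and, if it is non-empty, the set of singles. By the claim, this partition does not depend on the vertex. By Lemma \ref{split} it has only one part, so $|\mathcal I|\le2$.

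Suppose that the proposition fails. If $\mathcal I=\{1\}$, then the block of $1$ has rank two at every vertex. By Lemma \ref{persist} it is always the same block, contradicting Lemma \ref{small}. If $\mathcal I=\{1,2\}$, then at each vertex either $C_{12}$ is a block, or $1$ and $2$ are singles. A change between these states would occur across the span of $e_1,e_2$, and by (c) it would remove both roots $\pm(e_1-e_2)$ from $\Phi_u$. The last part of (P3) forbids this. So one state holds at every vertex. The first state contradicts Lemma \ref{small}, and the second contradicts Lemma \ref{split}.
\end{proof}

\section{Proof of Main theorem}\label{last}

\noindent{\bf Proof of Theorem \ref{main}.}
If $\eta=0$, take $c=0$. Otherwise let $u$ be given by Proposition \ref{one}. By Lemma \ref{ext}, $\eta=c\,\theta$ with $c>0$, where $\theta$ is an indivisible root spanning the same line as the essential block. Since $\eta\in\fa^+$, also $\theta\in\fa^+$. Every other $\alpha\in\Sigma_0^+$ has $c_u(\alpha)\le0$ or $\alpha(\eta)=0$. By (P5) and (P4),
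$$c^2\|\theta\|^2=F_u(\eta)\le c_u(\theta)\,\theta(\eta)\le\frac{d_\theta}2\,c\,\|\theta\|^2 .$$
So $c\le d_\theta/2$, and the theorem follows from \eqref{eta}.\qed

\medskip

\noindent{\bf Proof of Corollary \ref{gap}.}
The inequality is immediate. For $G=\op{SO}^\circ(p,q)$, normalize the metric so that the short roots $e_i$ have length $1$. They have multiplicity $p-q$, and the long roots have multiplicity $1$. For $p-q\ge2$ the bound is therefore $\|\rho\|^2-(p-q)^2/4$.

To approach it we deform a hyperbolic lattice, as Fraczyk and Oh \cite{FO} did for $q=2$. Let $\Ga_0<\op{SO}^\circ(p,1)$ be the fundamental group of a closed hyperbolic manifold with $q-1$ disjoint embedded totally geodesic hypersurfaces. Bending gives representations $\pi:\Ga_0\to G$, arbitrarily close to the inclusion, with Zariski dense image \cite[Appendix]{BeK}. By \cite[Theorem 1.4]{Ka}, given $\eps>0$, every $\pi$ close enough to the inclusion satisfies
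$$\|\mu(\pi(\gamma))-\mu(\gamma)\|\le\eps\|\mu(\gamma)\|+C_\eps\qquad(\gamma\in\Ga_0).$$
So $\pi$ is faithful and $\Ga=\pi(\Ga_0)$ is discrete. Its limit cone lies within angle $O(\eps)$ of $e_1$, so $\Ga$ is not a lattice. Its critical exponent, which is the maximum of $\psi_\Ga$ on the unit sphere \cite{Q1}, is at least $(p-1)/(1+\eps)$. Since $\rho(e_1)=(p+q-2)/2$, formula \eqref{wz} gives
$$\lambda_0(\Ga\ba X)\le\|\rho\|^2-(p-q)^2/4+O(\eps).$$
As $\eps$ is arbitrary, the bound is the infimum.\qed

\medskip

\noindent{\bf Proof of Corollary \ref{temp}.}
Let $\varphi\in\fa^+$ be invariant under $\mathrm i$. By \cite[Theorem 1.1]{LWW}, if $\psi_\Ga\le\rho+\varphi$, then the real part of the joint spectrum lies in the convex hull of the Weyl orbit of $\varphi$. This applies to $\varphi=c\,\theta$. By the same paper, $L^2(\Ga\ba G)$ is tempered if and only if $\psi_\Ga\le\rho$. If that inequality fails, then $c>0$, and Theorem \ref{main} gives $\psi_\Ga(\theta)>\rho(\theta)$.\qed

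\end{document}
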